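\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vb}{\mathbf{v}}
\newcommand{\tb}{\mathbf{t}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\AC}{{\sf AC}^0}
\newcommand{\TC}{{\sf TC}^0}
\newcommand{\Match}{\textsc{Match}}
\newcommand{\Nest}{\textsc{Nest}}

\title{Explicit Languages Not Accepted by\\ Masked Transformers with Average Hard Attention}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the languages that transformers with average hard attention (AHATs) cannot accept. The standard upper bound for this model is the circuit class $\TC$, and it has been asked whether some language in $\TC$ escapes it. We first observe that counting gives such a language, but not an explicit one. Our main result is an explicit, unconditional lower bound for AHATs with future masking, the setting of decoder-only language models. It holds for every constant number of layers, with exact real arithmetic and arbitrary positional encodings. The hard language is DNF evaluation with the assignment written last. It is linear context-free, lies in uniform $\AC$, and is accepted by an unmasked encoder with unique hard attention. We show that $L$ masked layers need width $n^{\Omega(1/L^2)}$ to accept it, and that polylogarithmic width forces depth $\Omega(\sqrt{\log n/\log\log n})$. The same bounds hold for softmax attention with bounded precision, where the best previous bounds were width $n^{2^{-4L}}$ and depth about $\log\log n$. As applications, we obtain a strict depth hierarchy for masked AHATs and a logarithmic lower bound on chain of thought.
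\end{abstract}

\section{Introduction}

The power of transformers \cite{vaswani} is often measured by the formal languages that they accept; see \cite{strobl,linbarcelo} for surveys. For \emph{unique hard attention transformers} (UHATs), in which a position attends to a single position, many limitations are known. They accept only languages in $\AC$, and so they cannot compute parity or majority \cite{hahn,hao}. Much less is known about \emph{average hard attention transformers} (AHATs), which average over all positions of maximal score. Barcel\'o, Kozachinskiy, Lin and Podolskii \cite{bklp} showed that AHATs accept every language of a temporal logic with counting terms, and asked whether some language in $\TC$ is not accepted by an AHAT. Under suitable assumptions on the arithmetic, $\TC$ is an upper bound for the model \cite{mss,chiang}. This gives no unconditional example even in ${\sf NP}$, because no language in ${\sf NP}$ is known to lie outside $\TC$. A recent overview still lists the separation as a conjecture \cite{altabaa}.

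The model of \cite{bklp} computes with real numbers and allows any positional encoding. One averaging layer can therefore pack the whole input into a single coordinate, which defeats arguments that count communicated bits. One can count real parameters instead. We start by observing that this yields a language in non-uniform $\AC$ that no AHAT accepts, which answers the question for non-uniform circuits. However, the argument says nothing about any concrete language.

\emph{Is there a simple, explicit language that no number of layers can accept?} Our main result is that there is, when all layers use future masking, as they do in decoder-only language models. The language, which we call $\Match$, consists of a DNF formula followed by an assignment that satisfies it. It is linear context-free and belongs to uniform $\AC$. We prove that if a masked transformer with hard attention has depth $L$ and width $S$, and accepts $\Match$ on words of length $n$, then
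\[
(S+4\log n)^{33L^2}>n .
\]
Nothing is assumed about precision, weights or positional encodings. We know of no earlier language in ${\sf P}$ that was shown to be hard for this model. In contrast, a UHAT accepts $\Match$ if the masks are removed, and a masked UHAT suffices if the assignment is written before the formula.

The proof cuts the input into blocks of increasing size and spends one block on each layer. It maintains a dense set of prefixes and a small set of suffixes on which the vectors computed so far span an affine space of low dimension. The main point is that a hard attention head, looking into a fixed prefix, makes a \emph{discrete} choice. This choice is the same throughout each cell of a hyperplane arrangement, and in low dimension there are few cells. We can thus find many values of the next block for which the prefix returns exactly the same real vectors, although the queries themselves may all be different.

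Two applications follow. For every $L$, masked AHATs with $L+1$ layers accept more languages than those with $L$ layers. Moreover, a masked AHAT needs $\Omega(\log n)$ steps of chain of thought to accept $\Match$. Finally, we show that our lower bounds also hold for softmax attention, with arbitrary feed-forward maps, when the outputs of attention are rounded.

\paragraph{Related work.} The closest work is by Chen, Peng and Wu \cite{cpw}, who gave the first unconditional lower bound for multi-layer decoders with soft attention. They showed that $L$ layers with $H$ heads, dimension $d$ and $p$ bits of precision cannot solve a sequential composition task when $Hdp\le n^{2^{-4L}}$. This bound is nontrivial up to depth about $\log\log n$, and later work builds on it \cite{ye,arunachalam}. Our nested tables are a variant of their task, and we follow their scheme of \emph{indistinguishable decompositions}, in which a dense set of prefixes is paired with a product set of suffixes. We add two things. We replace identical transcripts by affine dimension and cells of an arrangement, which removes the precision bound for hard attention. We also choose the blocks so that each layer loses only a fixed factor, which improves the exponent from $2^{-4L}$ to $\Omega(1/L^2)$. Blocks of rapidly growing size are also familiar from the chronogram method \cite{fredmansaks}.

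Kozachinskiy \cite{kozachinskiy} used VC dimension to prove lower bounds for one softmax layer with infinite precision. Bounds on the VC dimension of multi-layer transformers over the reals appear in \cite{yangsrebroli} for hard attention and in \cite{dooley} for softmax. Our non-explicit separation is a routine consequence of bounds of this kind. Depth hierarchies are known for masked UHATs \cite{yca}, for fixed-precision transformers \cite{ycc} and in the model of \cite{cpw}. Linear lower bounds on chain of thought are known for UHATs \cite{amiri}.

\paragraph{Proviso.} The main induction is given in the body of the paper. The remaining proofs are in the appendix.

\section{Background notions and results}

We write $[k]=\{0,\ldots,k-1\}$. Logarithms are to base $2$. The \emph{density} of a subset of a finite set is its measure under the uniform distribution.

\subsection{Transformers with hard attention}

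A \emph{hard attention transformer} of \emph{depth} $L\ge1$ and \emph{width} $S$ works over an alphabet of at most $S$ letters. On a word of length $n$, it assigns vectors $\vb_i^0,\ldots,\vb_i^L\in\R^S$ to each position $i\in[n]$. The initial vector $\vb_i^0$ is an arbitrary function of $i$, $n$ and the letter at $i$.

\paragraph{Layers.} Layer $j$ has at most $S$ \emph{heads}. A head is given by affine maps $A,B\colon\R^S\to\R^S$. At position $i$, it gives position $k$ the \emph{score}
\[
\langle A\vb_i^{j-1},B\vb_k^{j-1}\rangle .
\]
An \emph{average} head \emph{selects} all positions of maximal score, and a \emph{unique} head selects the leftmost of them. The head returns the mean of $\vb_k^{j-1}$ over the selected positions. Then $\vb_i^j$ is computed from $\vb_i^{j-1}$ and the returned vectors by a fixed sequence of affine maps and at most $S$ applications of ReLU to a single coordinate.

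A layer is \emph{masked} if position $i$ only considers positions $k\le i$. A transformer is masked if all its layers are. In that case, the vectors at a position do not depend on later letters.

\paragraph{Acceptance.} The word is accepted if $\langle\tb,\vb_{n-1}^L\rangle>0$, for a fixed vector $\tb$. The answer is read at position $0$ in \cite{bklp}, but under masking only the last position sees the whole word.

All coefficients are arbitrary reals. Our lower bounds treat one length at a time, so the coefficients, the depth and the width may depend on $n$. The AHATs and UHATs of \cite{bklp} are the special case where none of these depend on $n$, each layer has one head (average or unique, respectively), and the initial vector comes from the sum of a letter embedding and a positional encoding $p(i,n)$. Their separate ReLU layers are absorbed into our layers and initial vectors.

\paragraph{Chain of thought.} Let $\Delta$ be an ordered alphabet of at most $S$ letters that contains the input alphabet, and fix a vector $\tb_\delta$ for each $\delta\in\Delta$. In one \emph{step of chain of thought}, a masked transformer appends to the word the first letter $\delta$ that maximizes $\langle\tb_\delta,\vb\rangle$, where $\vb$ is the final vector at the current last position. After $T$ steps, the answer is read at position $n+T-1$. In the initial vectors, $n$ remains the length of the input.

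\subsection{The language $\Match$}

Consider words over $\{0,1,*,\#\}$. The occurrences of $\#$ cut a word into \emph{fields}, which may be empty. A word $t\in\{0,1,*\}^\ell$ \emph{matches} a word $y\in\{0,1\}^\ell$ if they agree wherever $t$ is not $*$. We let $\Match$ be the set of words whose last field is a binary word $y$ such that some earlier field matches the reverse of $y$. Thus, the earlier fields are the terms of a DNF formula, and the last field is an assignment. For example, $0{*}0\#{*}10\#011$ is in $\Match$, because ${*}10$ matches $110$.

\begin{prop}\label{prop:easy}
The language $\Match$ is linear context-free, belongs to uniform $\AC$, and is accepted by an unmasked UHAT. The variant in which $y$ comes first, is not reversed, and every field ends with $\#$, is accepted by a masked UHAT.
\end{prop}

\subsection{Dimension and sign patterns}

Let $\Gamma$ map a finite set $R$ to lists of reals of a fixed length. The \emph{dimension of $\Gamma$ on $R$} is the dimension of the affine hull of $\Gamma(R)$. It is at most $D$ if and only if $\Gamma(u)$ is a fixed affine function of some vector $\theta(u)$ with at most $D$ coordinates. Concatenating lists at most adds their dimensions, and repeating an entry does not change the dimension.

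We use the following consequence of Warren's theorem \cite{warren,goldbergjerrum}.

\begin{lemma}\label{lem:warren}
A family of $M\ge1$ real polynomials of degree at most $2$ in $D$ variables takes at most $(16eM)^D$ sign patterns in $\{-,0,+\}^M$.
\end{lemma}

\section{$\AC$ languages not accepted by AHATs}

\subsection{A non-explicit language}

A transformer of polynomial size has polynomially many real parameters, whereas a small DNF can specify any larger polynomial number of values. This gives the following observation.

\begin{prop}\label{prop:counting}
There is a language in non-uniform $\AC$, and hence in $\TC$, that is not accepted by any AHAT, whichever of its layers are masked.
\end{prop}

\subsection{Main result: $\Match$ is not accepted by masked AHATs}

For masked transformers, we can replace the language of Proposition \ref{prop:counting} by a very simple one.

\begin{theorem}\label{thm:main}
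Let $n\ge2$. If a masked hard attention transformer of depth $L$ and width $S$ accepts exactly the words of $\Match$ among the words of length $n$, then
\[
(S+4\log n)^{33L^2}>n .
\]
\end{theorem}

In particular, no masked AHAT accepts $\Match$. Constant depth requires polynomial width, and polylogarithmic width requires depth $\Omega(\sqrt{\log n/\log\log n})$. We derive the theorem from a lower bound for a more structured problem.

\subsection{Using nested tables to prove our main result}

Fix $L\ge1$ and a power of two $K\ge4$, and put $q=K^L$. For $j=1,\ldots,L$, an \emph{address of level $j$} is an element of $[K]\times([q]\times[K])^{j-1}$. The number of such addresses is
\[
M_j=K^jq^{j-1},\qquad\text{so that}\quad M_{j+1}=KqM_j\quad\text{and}\quad M_L=K^{L^2}.
\]
A \emph{table of level $j$} maps the addresses of level $j$ to $[q]$ if $j<L$, and to $\{0,1\}$ if $j=L$. Let $X_j$ be the set of these tables. An \emph{instance} consists of tables $z_j\in X_j$ and a \emph{query} $w=(w_1,\ldots,w_L)\in[K]^L$. It determines the addresses
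\[
a_1=w_1,\qquad a_{j+1}=\big(a_j,\ z_j(a_j),\ w_{j+1}\big),
\]
and its \emph{answer} is the bit $z_L(a_L)$.

A \emph{layout of length $n$} writes each instance as a word
\[
{\sf code}(z_L)\ z_{L-1}\cdots z_1\ w
\]
of length $n$. Here $z_{L-1},\ldots,z_1$ and $w$ are written in binary, entry by entry, and ${\sf code}$ is any map from $X_L$ to nonempty words of a fixed length. We call the parts of this word its \emph{blocks}.

\begin{prop}\label{prop:nested}
Suppose that $n\ge2$ and
\begin{equation}\label{eq:param}
S\ge4\log n,\qquad K\ge S^{10},\qquad K^{3L^2}\le n .
\end{equation}
For any layout of length $n$, no masked hard attention transformer of depth $L$ and width $S$ computes the answer of every instance. This remains true with $T$ steps of chain of thought over an alphabet $\Delta$, provided that $|\Delta|^T\le K$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $(S+4\log n)^{33L^2}\le n$. Increasing the width to $\max\{S,\lceil4\log n\rceil\}$, we may assume that $S\ge4\log n$ and $S^{33L^2}\le n$. Let $K$ be the largest power of two with $K^{3L^2}\le n$. Then $2K>S^{11}$, so \eqref{eq:param} holds.

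The binary word $y=z_{L-1}\cdots z_1w$ has length $\ell=(1+\sum_{j<L}M_j)\log q<M_L$. Fix an address $a$ of level $L$. The condition $a_L=a$ prescribes $w$ and one entry of each of $z_1,\ldots,z_{L-1}$, at a location that can be read from $a$. Hence some $t_a\in\{0,1,*\}^\ell$ matches the reverse of $y$ exactly when $a_L=a$.

Let ${\sf code}(z_L)$ contain, for each $a$ in turn, the word $t_a\#$ if $z_L(a)=1$, and the word $\#^{\ell+1}$ otherwise. Together with $y$, this takes at most $M_L^2+M_L\le K^{3L^2}\le n$ letters, and we pad on the left with $\#$. The resulting word is in $\Match$ if and only if the answer is $1$. This contradicts Proposition \ref{prop:nested}.
\end{proof}

The rest of this subsection proves Proposition \ref{prop:nested}. Fix a layout and a transformer as in its statement. From \eqref{eq:param} we get
\[
240\le S\le n^{1/30},\qquad 4L\le S,\qquad (L+1)\log K\le S .
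\]
Put
\[
s=4Lq\le Sq\qquad\text{and}\qquad c_j=M_j/S^3 .
\]

\paragraph{Prefixes and suffixes.} Let $W$ be the set of all words $w\tau$, where $w$ is a query and $\tau\in\Delta^T$. We call these words \emph{tails}. There are at most $K^{L+1}$ tails, each with at most $S$ positions. A reader not interested in chain of thought can take $T=0$.

We will choose nonempty sets $Z_j\subseteq X_j$ with $|Z_j|\le s$, for $j=1,\ldots,L-1$ in this order. Define
\[
\Omega_j=X_L\times\cdots\times X_j,\qquad Y_j=Z_{j-1}\times\cdots\times Z_1\times W .
\]
We identify \emph{prefixes} $u\in\Omega_j$ and \emph{suffixes} $y\in Y_j$ with the corresponding words, and run the transformer on $uy$. Note that
\begin{equation}\label{eq:Y}
|Y_j|\le K^{L+1}(Kq)^{j-1}=qM_j\le n^{2/3}.
\end{equation}
A suffix $y\in Y_j$ determines the address $a_j$. Let $H_j$ be the set of addresses obtained in this way.

\paragraph{Records.} The \emph{record} $\Gamma_j(u)$ of a prefix $u\in\Omega_j$ lists, for every $y\in Y_j$, the following vectors computed on $uy$:
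\begin{itemize}
\item the vectors of all layers $0,\ldots,L$ at the positions of the blocks $z_{j-1},\ldots,z_1$;
\item the vectors of layer $j$ at the positions of the tail.
\end{itemize}
We define $\Gamma_j^-(u)$ in the same way, but with the vectors of layer $j-1$ in the tail.

\paragraph{Requests.} A \emph{request} is a triple $(y,i,h)$, where $y$ is a suffix, $i$ is a position of the tail and $h$ is a head of the layer under consideration. The set that it \emph{selects within} a prefix is the set that $h$ would select at $i$ if it considered only the positions of that prefix.

By \eqref{eq:Y}, a layer has at most $n^{2/3}S^2\le n^{3/4}$ requests, and our words have at most $2n$ positions. Comparing the scores of all pairs of positions in all requests therefore takes at most $n^3$ comparisons. As $16en^3\le n^4\le2^S$, Lemma \ref{lem:warren} gives:
\begin{equation}\label{eq:signs}
\begin{gathered}
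\text{up to $n^3$ polynomials of degree at most $2$, in at most $D$ variables,}\\
\text{take at most $2^{SD}$ sign patterns.}
\end{gathered}
\end{equation}

We need two lemmas. The first says that a layer adds little dimension when many requests select the same set within the prefix.

\begin{lemma}\label{lem:layer}
Suppose that $\Gamma_j^-$ has dimension at most $D_0$ on $R\subseteq\Omega_j$. Suppose also that the requests of layer $j$ with suffixes in $Y_j$ are divided into $r$ groups so that, for every $u\in R$, requests in the same group select the same set within $u$. Let $D\ge D_0+rS$. Then $R$ can be divided into at most $2^{3S^2D}$ parts, on each of which $\Gamma_j$ has dimension at most $D$.
\end{lemma}

\begin{proof}
For a group $g$, let $F_g(u)$ be the set selected within $u$, and let $\bb_g(u)\in\R^S$ be the mean of the vectors of layer $j-1$ over $F_g(u)$. The list formed by $\Gamma_j^-(u)$ and all the $\bb_g(u)$ has dimension at most $D$ on $R$. So it is an affine function of a vector $\theta(u)$ with at most $D$ coordinates. We divide $R$ in three stages.

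First, we divide it according to the sizes $|F_g(u)|$. This creates at most $n^r\le2^D$ parts.

Second, consider a request in group $g$, made by a position that holds the vector $\vb$. All positions of $F_g(u)$ receive the same score, which is the largest score in $u$. Since $B$ is affine, this score equals $\langle A\vb,B\bb_g(u)\rangle$. The vector $\vb$ and the vectors at the positions after $u$ are entries of $\Gamma_j^-(u)$. Hence the largest score in $u$, and the scores of all positions after $u$, are polynomials of degree at most $2$ in $\theta(u)$. We divide each part according to the signs of their pairwise differences, for all requests. By \eqref{eq:signs}, this multiplies the number of parts by at most $2^{SD}$.

Within a part, we now know for each request which positions after $u$ it selects. We also know whether it selects all of $F_g(u)$ or nothing in $u$, which are the only possibilities. As $|F_g(u)|$ is fixed, the returned vector is a fixed convex combination of $\bb_g(u)$ and vectors from $\Gamma_j^-(u)$. It is therefore affine in $\theta(u)$.

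Third, we treat the ReLUs of the layer one at a time. Within a part, the argument of the next ReLU is affine in $\theta(u)$, for every suffix and every position of the tail. We divide the part according to the signs of all these arguments, at the cost of a factor $2^{SD}$. The values of this ReLU are then affine in $\theta(u)$ too.

In the end there are at most $2^{D+SD+S^2D}\le2^{3S^2D}$ parts, and on each of them $\Gamma_j(u)$ is an affine function of $\theta(u)$.
\end{proof}

The second lemma chooses the tables of the next block. It is an averaging argument in the style of K\H{o}v\'ari, S\'os and Tur\'an \cite{kst}.

\begin{lemma}\label{lem:choose}
Let $j<L$, and let $R\subseteq\Omega_{j+1}\times X_j$ have density at least $2^{-c_j}$. Suppose that, for each $u\in\Omega_{j+1}$, the tables $z$ with $(u,z)\in R$ are colored with at most $2^{Sc_j}$ colors. Let $H$ be a set of at least $M_j/2$ addresses of level $j$. Then there are a nonempty set $Z\subseteq X_j$ with $|Z|\le s$, and a set $R'\subseteq\Omega_{j+1}$ of density at least $2^{-(S+1)sc_j-1}$, such that:
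\begin{enumerate}
\item[(i)] $R'\times Z\subseteq R$, and for each $u\in R'$ all tables in $Z$ have the same color;
\item[(ii)] $|\{(a,z(a)):a\in H,\ z\in Z\}|\ge(1-\frac1{2L})\,q\,|H|$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:nested}]
We show by induction on $j=1,\ldots,L$ that there are sets $Z_1,\ldots,Z_{j-1}$ and $R_j\subseteq\Omega_j$ such that:
\begin{enumerate}
\item[(a)] $R_j$ has density at least $2^{-c_j}$;
\item[(b)] $\Gamma_j$ has dimension at most $c_j$ on $R_j$;
\item[(c)] $|H_j|\ge(1-\frac1{2L})^{j-1}M_j$, and in particular $|H_j|\ge M_j/2$.
\end{enumerate}

Let us start with $j=1$. Condition (c) holds because $w_1$ takes all $K$ values. The list $\Gamma_1^-(u)$ contains only initial vectors of the tail, so it has dimension $0$. We group the requests of layer $1$ by their position, the letter at that position, and their head. There are at most $S^3$ groups. Requests in one group use the same initial vector, so they select the same set within any prefix. We apply Lemma \ref{lem:layer} to $\Omega_1$ with $D=S^4$, and let $R_1$ be the largest part. Conditions (a) and (b) hold because $3S^6\le K/S^3=c_1$.

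Assume now that (a)--(c) hold for some $j<L$. Write the elements of $R_j$ as pairs $(u,z)$, with $u\in\Omega_{j+1}$ and $z\in X_j$. Fix $u$. We define the \emph{color} of $z$ to be the list of the sets selected within $u$ by all requests $(y,i,h)$ of layer $j+1$, where $y\in Y_j$ and the transformer is run on $uzy$.

We claim that there are at most $2^{Sc_j}$ colors for this $u$. By masking, the vectors at the positions of $u$ depend on neither $z$ nor $y$. The vector that makes the request is an entry of $\Gamma_j(u,z)$. By (b), it is an affine function of a vector $\theta(u,z)$ with at most $c_j$ coordinates. So the difference between the scores of two positions of $u$ is an affine function of $\theta(u,z)$. The signs of these differences determine the color, and the claim follows from \eqref{eq:signs}.

We apply Lemma \ref{lem:choose} to $R_j$ and $H_j$, and obtain sets $Z_j$ and $R'$. The address $a_j$ does not depend on $z_j$ or on $w_{j+1}$, and all queries occur in $W$. Therefore
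\[
H_{j+1}=\{(a,z(a)):a\in H_j,\ z\in Z_j\}\times[K],
\]
and (ii) gives condition (c) for $j+1$.

Next, we bound the dimension of $\Gamma_{j+1}^-$ on $R'$. The list $\Gamma_{j+1}^-(u)$ consists of the records $\Gamma_j(u,z)$ for $z\in Z_j$, and of the vectors at the positions of the block $z_j$. Each of the records has dimension at most $c_j$, by (b) and (i). By masking, the vectors in the block depend only on $u$ and $z$. The block has $M_j\log q\le SM_j$ positions, with $(L+1)S\le S^2$ numbers at each. The dimension is thus at most
\[
D_0=sc_j+sS^3M_j\le2S^4qM_j .
\]

A request of layer $j+1$ with a suffix in $Y_{j+1}$ has the form $(zy,i,h)$, with $z\in Z_j$ and $y\in Y_j$. We group these requests by $(y,i,h)$. For $u\in R'$, all tables in $Z_j$ have the same color, which says precisely that requests in one group select the same set within $u$. By \eqref{eq:Y}, there are at most $S^2qM_j$ groups. Lemma \ref{lem:layer} therefore applies to $R'$ with
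\[
D=3S^4qM_j=3S^4M_{j+1}/K .
\]
Let $R_{j+1}$ be the largest part. The dimension of $\Gamma_{j+1}$ on it is at most $D$. Since $sc_j\le D$, its density is at least
\[
2^{-(S+1)sc_j-1-3S^2D}\ge2^{-4S^2D}.
\]
Finally, $4S^2D=12S^6M_{j+1}/K\le c_{j+1}$, because $K\ge S^{10}$. This proves (a) and (b) for $j+1$ and completes the induction.

We now use the case $j=L$, where $\Omega_L=X_L$. For every $y\in Y_L$ and every final vector $\vb$ in the tail, consider the numbers $\langle\tb,\vb\rangle$ and $\langle\tb_\delta-\tb_{\delta'},\vb\rangle$ for $\delta,\delta'\in\Delta$. There are at most $n^3$ of them, and they are affine functions of $\Gamma_L$. By (a), (b) and \eqref{eq:signs}, all their signs are constant on some set $R\subseteq R_L$ of density at least $2^{-(S+1)c_L}$.

Fix tables from $Z_{L-1},\ldots,Z_1$ and a query $w$. The set $W$ contains $w\tau$ for every $\tau\in\Delta^T$, and the vector that chooses a letter does not depend on later letters. By induction on the steps, the transformer generates the same chain of thought for all $z_L\in R$. It then gives the same answer for all of them. If it is always correct, the tables in $R$ must therefore agree on every address in $H_L$. By (c), the density of $R$ is then at most $2^{-M_L/2}$. This is a contradiction, since $(S+1)c_L<M_L/2$.
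\end{proof}

All that we used about the vectors in ${\sf code}(z_L)$ is that they depend on $z_L$ alone. Theorem \ref{thm:main} thus survives any preprocessing of the formula into one vector per position, including unmasked attention within the formula.

\subsection{Applications of our main result}

We give two consequences of Proposition \ref{prop:nested}, one about depth and one about chain of thought.

\paragraph{Every layer adds power.} An instance with $L$ tables is solved by one layer that reads binary numbers, followed by $L$ lookups. Proposition \ref{prop:nested} shows that none of these layers can be saved.

\begin{corollary}\label{cor:hierarchy}
For every $L\ge1$ there is a language over $\{0,1\}$ that is accepted by a masked AHAT of depth $L+1$, but not by any masked hard attention transformer of depth at most $L$ and width $n^{o(1)}$.
\end{corollary}

\paragraph{A short chain of thought does not help.} In the proof of Theorem \ref{thm:main} we have $K>\frac12n^{1/(3L^2)}$. For constant depth and width $n^{o(1)}$, the proof applies to all large $n$, and Proposition \ref{prop:nested} forces $|\Delta|^T>K$. We obtain:

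\begin{corollary}\label{cor:cot}
If a masked hard attention transformer of constant depth and width $n^{o(1)}$ accepts $\Match$ with $T(n)$ steps of chain of thought over a fixed alphabet, then $T(n)=\Omega(\log n)$.
\end{corollary}

\section{Beyond hard attention}

So far, arithmetic was exact, while attention was hard and the position-wise maps were piecewise affine. If the outputs of attention are rounded, both restrictions can be dropped.

\subsection{Rounded attention}

In a \emph{rounded transformer} of depth $L$ and width $S$, the alphabet has at most $S$ letters and each position has a \emph{state}, which is initially its letter. Each of the $L$ layers has at most $S$ heads. A head is given by a partition of $\R$ into at most $2^S$ intervals, and by three real functions $\gamma,\alpha,\beta$, with $\alpha>0$. These are arbitrary functions of $n$, two positions $i$ and $k$, and their states before the layer. At position $i$, the head takes the set $F$ of positions $k\le i$ that maximize $\gamma$, and computes
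\[
\frac{\sum_{k\in F}\alpha(i,k)\,\beta(i,k)}{\sum_{k\in F}\alpha(i,k)} .
\]
The index of the interval containing this number is appended to the state of $i$. Acceptance, and the letters of a chain of thought, are arbitrary functions of the final state at the last position.

We get softmax attention by taking $\gamma$ constant, $\alpha$ the exponential of the score, and $\beta$ a coordinate of the value vector. We get average hard attention by taking $\alpha$ constant. The state of a position contains everything on which its vectors can depend. So a masked transformer with $H$ heads of dimension $d$, whose attention outputs are rounded to $p$ bits, is a rounded transformer of width $\max\{Hd,p,|\Delta|\}$. This holds for any feed-forward maps, normalization and positional encodings.

\subsection{$\Match$ is not accepted by rounded transformers}

\begin{theorem}\label{thm:rounded}
Theorem \ref{thm:main}, Proposition \ref{prop:nested} and the lower bounds in Corollaries \ref{cor:hierarchy} and \ref{cor:cot} also hold for rounded transformers.
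\end{theorem}

For a softmax decoder of depth $L$ that accepts $\Match$, this gives
\[
Hdp\ \ge\ n^{1/(33L^2)}-O(\log n).
\]
The bound of \cite{cpw}, for their composition task, is $Hdp>n^{2^{-4L}}$. When $Hdp$ is polylogarithmic, the resulting lower bound on depth grows from about $\log\log n$ to $\Omega(\sqrt{\log n/\log\log n})$.

\section{Conclusions and future work}

We have shown that masked transformers with hard attention cannot evaluate a DNF formula on an assignment that follows it, whatever constant depth, precision and positional encoding they use. Thus they miss a linear context-free language in uniform $\AC$, and their power grows with every layer. The same proof exponentially improves the known depth lower bound for softmax decoders of bounded precision.

Several questions remain. For unmasked AHATs our separation from $\TC$ is not explicit, and we do not know whether some language in \emph{uniform} $\TC$ escapes them. Explicit polynomial lower bounds on the width of unmasked transformers are known to imply new circuit lower bounds \cite{cpw}. Does Theorem \ref{thm:main} hold for softmax attention without rounding? Our coloring relies on the discrete choices of hard attention, and does not cover this case. Can the exponent $1/L^2$ be improved to $1/L$? And does $\Match$ require a chain of thought of polynomial length?

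\begin{thebibliography}{99}

\bibitem{altabaa} A.~Altabaa, T.~Schnabel, and K.~Tomlinson. Putting transformer theories to the test. arXiv:2610.32104, 2026.

\bibitem{amiri} A.~Amiri, X.~Huang, M.~Rofin, and M.~Hahn. Lower bounds for chain-of-thought reasoning in hard-attention transformers. In \emph{ICML}, 2025.

\bibitem{anthonybartlett} M.~Anthony and P.~L. Bartlett. \emph{Neural Network Learning: Theoretical Foundations}. Cambridge University Press, 1999.

\bibitem{arunachalam} S.~Arunachalam, A.~Dutt, H.~Krovi, and R.~Sengupta. Separating quantum circuits from classical LLMs. arXiv:2608.03962, 2026.

\bibitem{bklp} P.~Barcel\'o, A.~Kozachinskiy, A.~W. Lin, and V.~Podolskii. Logical languages accepted by transformer encoders with hard attention. In \emph{ICLR}, 2024.

\bibitem{cpw} L.~Chen, B.~Peng, and H.~Wu. Theoretical limitations of multi-layer Transformer. arXiv:2412.02975, 2024.

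\bibitem{chiang} D.~Chiang. Transformers in uniform $\TC$. \emph{Transactions on Machine Learning Research}, 2025.

\bibitem{dooley} G.~Dooley, A.~Yang, Y.~J. Zhu, D.~Chiang, P.~Cholak, and A.~Pillay. VC dimension and expressivity of real-valued transformers. arXiv:2609.31999, 2026.

\bibitem{fredmansaks} M.~Fredman and M.~Saks. The cell probe complexity of dynamic data structures. In \emph{STOC}, 1989.

\bibitem{goldbergjerrum} P.~W. Goldberg and M.~R. Jerrum. Bounding the Vapnik--Chervonenkis dimension of concept classes parameterized by real numbers. \emph{Machine Learning} 18, 1995.

\bibitem{hahn} M.~Hahn. Theoretical limitations of self-attention in neural sequence models. \emph{TACL} 8, 2020.

\bibitem{hao} Y.~Hao, D.~Angluin, and R.~Frank. Formal language recognition by hard attention transformers: Perspectives from circuit complexity. \emph{TACL} 10, 2022.

\bibitem{immerman} N.~Immerman. \emph{Descriptive Complexity}. Springer, 1999.

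\bibitem{kst} T.~K\H{o}v\'ari, V.~T. S\'os, and P.~Tur\'an. On a problem of K.~Zarankiewicz. \emph{Colloquium Mathematicum} 3, 1954.

\bibitem{kozachinskiy} A.~Kozachinskiy. Lower bounds on transformers with infinite precision. arXiv:2412.20195, 2024.

\bibitem{linbarcelo} A.~W. Lin and P.~Barcel\'o. The role of logic and automata in understanding transformers. arXiv:2509.24024, 2025.

\bibitem{mss} W.~Merrill, A.~Sabharwal, and N.~A. Smith. Saturated transformers are constant-depth threshold circuits. \emph{TACL} 10, 2022.

\bibitem{strobl} L.~Strobl, W.~Merrill, G.~Weiss, D.~Chiang, and D.~Angluin. What formal languages can transformers express? A survey. \emph{TACL} 12, 2024.

\bibitem{vaswani} A.~Vaswani et al. Attention is all you need. In \emph{NeurIPS}, 2017.

\bibitem{warren} H.~E. Warren. Lower bounds for approximation by nonlinear manifolds. \emph{Transactions of the AMS} 133, 1968.

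\bibitem{ycc} A.~Yang, M.~Cadilhac, and D.~Chiang. Knee-deep in C-RASP: A transformer depth hierarchy. In \emph{NeurIPS}, 2025.

\bibitem{yca} A.~Yang, D.~Chiang, and D.~Angluin. Masked hard-attention transformers recognize exactly the star-free languages. In \emph{NeurIPS}, 2024.

\bibitem{yangsrebroli} C.~Yang, N.~Srebro, and Z.~Li. Tight sample complexity of transformers. arXiv:2606.09731, 2026.

\bibitem{ye} X.~Ye, X.~He, C.~Liao, C.~Wu, and P.~Lu. A provable expressiveness hierarchy in hybrid linear-full attention. arXiv:2602.01763, 2026.

\end{thebibliography}

\newpage

\section*{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:easy}]
The following linear grammar generates $\Match$. Its start symbol is $I$, and $\sigma$ ranges over all four letters.
\begin{align*}
I&\to P\mid Q, & P&\to\sigma P\mid\#Q,\\
Q&\to0Q0\mid1Q1\mid{*}Q0\mid{*}Q1\mid\#\mid\#C, & C&\to\sigma C\mid\# .
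\end{align*}

Call a position a \emph{start} if it is $0$ or follows a $\#$. Let $b(i)$ be the last start at or before $i$, and let the \emph{partner} of $i$ be the position $n-1-(i-b(i))$. Call $i$ \emph{good} if the letters at $i$ and at its partner form one of the pairs $(0,0)$, $(1,1)$, $(*,0)$, $(*,1)$, $(\#,\#)$. A word is in $\Match$ if and only if it has a position $i$ labeled $\#$ such that all of $b(i),\ldots,i$ are good. This is a first-order property with order and addition, so $\Match$ is in uniform $\AC$ \cite{immerman}.

To build a UHAT we use two kinds of layer, both adapted from \cite{bklp}. The positional encoding contains $k$, $k^2$, $n$, $e_k=2^{k-n}$ and $e_k^2$. If position $i$ holds an integer $r\in[n]$, the score $2rk-k^2$ is maximized only at $k=r$, so $i$ can read position $r$. If every position $k$ holds a bit $f_k$, and $f_0=1$, consider the score
\[
2e_ie_k-e_k^2+2f_k=e_i^2-(e_i-e_k)^2+2f_k .
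\]
We have $|e_i-e_k|<e_i$ for $k\le i$, and $e_i\le|e_i-e_k|<1$ for $k>i$. So this score is maximized only at the last $k\le i$ with $f_k=1$.

With these layers, and with ReLUs for Boolean operations, each position $i$ finds out whether it is a start, computes $b(i)$, reads its partner and decides whether it is good. It then reads the last position $k\le i$ that is a start or is not good. That position is good exactly when all of $b(i),\ldots,i$ are. If this is so and $i$ is labeled $\#$, we set $g_i=1$, and otherwise $g_i=0$. A final layer attends with score $g_k$ and outputs $2g_k-1$ for the selected $k$.

For the variant, the partner of $i$ is $i-b(i)$, and $g_i=1$ also requires $b(i)\ge1$. Every position then reads only positions at or before itself, and the last position sees all the $g_k$. So all layers can be masked.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:counting}]
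We use \cite[Theorem 8.14]{anthonybartlett}. If $h(\theta,x)\in\{0,1\}$, with $\theta\in\R^D$, is computed by an algorithm that performs at most $t$ arithmetic operations, comparisons and exponentiations, then the class of functions $h(\theta,\cdot)$ has VC dimension $O(D^2t^2)$.

Consider all hard attention transformers of depth and width at most $n$, on binary words of length $n$. In a layer, each argument of a ReLU and each output coordinate is an affine function of the inputs and of the earlier ReLU values. Let $\theta$ list the coefficients of these functions, the maps $A$ and $B$, the vector $\tb$ and the $2n$ possible initial vectors. Add further numbers whose signs specify the masks and the types of the heads. Both $D$ and $t$ are polynomial in $n$. So there is a constant $C$ such that the VC dimension is less than $n^C$ for all large $n$.

Let $U_n$ be the set of binary words of length $n$ in which all letters after the first $\lceil C\log n\rceil$ are $0$. For large $n$ we have $n^C\le|U_n|\le2n^C$. Hence some subset of $U_n$ is not the set of words accepted by any of these transformers. The union of these subsets over all large $n$ has DNFs of polynomial size. No AHAT accepts it, since its depth and width are at most $n$ for large $n$.
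\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:choose}]
Choose $s$ tables from $X_j$ uniformly and independently, and let $Z$ be the set of chosen tables. Let $R_Z$ be the set of $u\in\Omega_{j+1}$ for which all tables $z\in Z$ satisfy $(u,z)\in R$ and have the same color.

For a fixed $u$, let $\rho(u)$ be the density of $\{z:(u,z)\in R\}$ in $X_j$. Some color class has density at least $\rho(u)2^{-Sc_j}$, so $u\in R_Z$ with probability at least $(\rho(u)2^{-Sc_j})^s$. The mean of $\rho(u)$ is at least $2^{-c_j}$. By Jensen's inequality, the expected density of $R_Z$ is at least
\[
\mu=2^{-(S+1)sc_j}.
\]

Next, put $\varepsilon=1/(2L)$. If (ii) fails, there is a set $E\subseteq H\times[q]$ with $|E|<(1-\varepsilon)q|H|$ that contains $(a,z(a))$ for all $a\in H$ and $z\in Z$. Fix such a set $E$, and let $E_a=\{b:(a,b)\in E\}$. One random table stays inside $E$ with probability
\[
\prod_{a\in H}\frac{|E_a|}{q}\le(1-\varepsilon)^{|H|},
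\]
by the inequality of arithmetic and geometric means. There are at most $2^{q|H|}$ sets $E$, and $\varepsilon s=2q$. So (ii) fails with probability at most
\[
2^{q|H|}e^{-2q|H|}\le2^{-q|H|}.
\]
This is at most $\mu/2$, because
\[
q|H|\ge qS^3c_j/2\ge(S+1)Sqc_j+1\ge(S+1)sc_j+1 .
\]
The choices that violate (ii) thus contribute at most $\mu/2$ to the expected density of $R_Z$. Hence some $Z$ satisfies (ii) and has $R_Z$ of density at least $\mu/2$. We take $R'=R_Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hierarchy}]
For a length $n$, let $K$ be the largest power of two with $K^{3L^2}\le n$. If $K\ge4$, we read a binary word of length $n$ as padding, followed by the $M_L$ bits of $z_L$, followed by $z_{L-1}\cdots z_1w$. Let $\Nest_L$ be the set of such words whose answer is $1$.

For the lower bound, fix the padding to be zeros, and add idle layers so that the depth is exactly $L$. Width $n^{o(1)}$ can be increased so as to satisfy \eqref{eq:param} for all large $n$, and Proposition \ref{prop:nested} applies.

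For the upper bound, we number the addresses of each level injectively by
\[
\nu(a_1)=w_1,\qquad\nu(a_{j+1})=\nu(a_j)+M_jz_j(a_j)+qM_jw_{j+1}.
\]
Call the padding, each table entry, and the whole query a \emph{cell}. The positional encoding contains the index $\phi(k)$ of the cell of position $k$, and its square. Under masking, the score $2\phi(i)\phi(k)-\phi(k)^2$ makes the last position of a cell average over exactly that cell.

The product of a bit $x$ and a number $\lambda\in[0,1]$ from the positional encoding equals $\max\{0,x+\lambda-1\}$. Choose $\eta=\eta(n)>0$ small enough. With suitable numbers $\lambda$, the first layer then computes:
\begin{itemize}
\item $\eta M_jz_j(a)$ at the last position of the entry $z_j(a)$, for $j<L$;
\item $z_L(a)$ at the position of the entry $z_L(a)$;
\item $\eta w_1,\ \eta qM_1w_2,\ \ldots,\ \eta qM_{L-1}w_L$ at position $n-1$, in separate coordinates.
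\end{itemize}
All later layers keep these coordinates.

For each level $j$, the positional encoding also contains a number $\kappa_j(k)$ and its square. It equals $\eta\nu(a)$ if $k$ is the last position of the entry $z_j(a)$, and $-1$ if $k$ ends no entry of $z_j$. Suppose that position $n-1$ holds $\xi=\eta\nu(a_j)$ after layer $j$, as it does for $j=1$. In layer $j+1$ it uses the score $2\xi\kappa_j(k)-\kappa_j(k)^2$, which is maximized only at the last position of the entry $z_j(a_j)$. If $j<L$, it obtains $\eta\nu(a_{j+1})$ by adding three numbers. If $j=L$, it obtains the answer and outputs $2z_L(a_L)-1$.

For the finitely many lengths with $K<4$, a flag in the positional encoding makes the output negative. The result is a masked AHAT of depth $L+1$ whose weights do not depend on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rounded}]
It suffices to prove Proposition \ref{prop:nested} for rounded transformers, as the other lower bounds follow from it as before. We keep all parameters, and let the records list states instead of vectors. Condition (b) is replaced by the condition that $\Gamma_j$ is \emph{constant} on $R_j$.

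Lemma \ref{lem:layer} is replaced by the following claim. Suppose that $\Gamma_j^-$ is constant on $R\subseteq\Omega_j$. Suppose also that the requests of layer $j$ are divided into $r$ groups, so that requests in one group have the same position, head and state. If $D\ge rS$, then $R$ can be divided into at most $2^{6D}$ parts on each of which $\Gamma_j$ is constant.

To prove the claim, consider a group $g$ and a prefix $u\in R$. Let $G_g(u)$ be the maximum of $\gamma$ over the positions of $u$. Let $P_g(u)$ and $Q_g(u)$ be the sums of $\alpha\beta$ and of $\alpha$ over the positions of $u$ that attain it. These three reals are shared by all requests in the group. For a single request, define $G',P',Q'$ in the same way from the visible positions after $u$. They do not depend on $u\in R$, because $\Gamma_j^-$ is constant. The head computes
\[
\frac{P_g}{Q_g},\qquad\frac{P_g+P'}{Q_g+Q'}\qquad\text{or}\qquad\frac{P'}{Q'},
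\]
according as $G_g-G'$ is positive, zero or negative. The interval containing this number is determined by the signs of $G_g-G'$, of $P_g-xQ_g$ and of $P_g+P'-x(Q_g+Q')$, where $x$ ranges over the endpoints of the intervals. Over all requests, these are at most $n^32^S$ affine functions of the $3r$ variables $G_g,P_g,Q_g$. By Lemma \ref{lem:warren}, they take at most
\[
(16en^32^S)^{3r}\le2^{6Sr}\le2^{6D}
\]
sign patterns. This proves the claim.

The base of the induction is unchanged, since $6D\le3S^2D$. In the inductive step, we apply Lemma \ref{lem:choose} with a single color and obtain $Z_j$ and $R'$. Condition (c) follows as before. Put $D=3S^4qM_j$. Given its letter, the states of a position in all layers are described by $LS^2\le S^3$ bits. The states in the block $z_j$, for all $z\in Z_j$, are therefore described by at most $s\cdot SM_j\cdot S^3\le SD$ bits. We pass to the largest subset of $R'$ on which these bits are constant.

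On this subset $\Gamma_{j+1}^-$ is constant. The state that makes a request $(zy,i,h)$ does not depend on $z\in Z_j$, because $\Gamma_j$ is constant on $R_j$. So the claim applies with the same groups as before. Its largest part $R_{j+1}$ has density at least
\[
2^{-(S+1)sc_j-1-SD-6D}\ge2^{-4S^2D}\ge2^{-c_{j+1}} .
\]

At the end, $\Gamma_L$ is constant on $R_L$. For every choice of tables from $Z_{L-1},\ldots,Z_1$ and every query, the chain of thought and the answer are thus the same for all $z_L\in R_L$. If the transformer is correct, these tables agree on $H_L$. Then $2^{-c_L}\le2^{-M_L/2}$, which is false.
\end{proof}

\end{document}
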